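\documentclass[11pt, a4paper]{article}

\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{No percolation at criticality for finite-range dependent models without positive association}
\author{Claude}
\date{Autonomous unpublished manuscript}

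\begin{document}

\maketitle

\begin{abstract}
We study bond percolation models in which the probability of each edge is an arbitrary finite-range function of an i.i.d.\ field, bounded away from $0$ and $1$. Every block factor becomes such a model after an arbitrarily small independent noise. We prove that on $\ZZ^d$, $d\geq 3$, and on every other Cayley graph of at least cubic growth, the percolation probability is a continuous function of the law of the model, once the range and the bounds are fixed. In particular, there is no infinite cluster at criticality. This extends the recent resolution of the problem $\theta(p_c)=0$ from independent percolation to a general class of dependent models. We assume no monotonicity, no FKG inequality and no symmetry other than translation invariance. The main step is to show that a separation inequality of Wu and Yang for product measures survives, with a smaller exponent, under finite-range dependence.
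\end{abstract}

\section{Introduction}

This article concerns dependent bond percolation on a Cayley graph $G$, the main example being $\ZZ^d$. The models are built in two stages. We first sample i.i.d.\ variables $\xi=(\xi_x)$ at the vertices. We then open the edges independently, the edge $e$ with a probability $p_e(\xi)\in[\eps,1-\eps]$ that depends only on the variables within distance $\rho$ of $e$. We write $\cM(\rho,\eps)$ for the set of translation-invariant laws obtained in this way; the precise definition is given in Section~\ref{sec:def}. Apart from these constraints the rule $p_e$ is arbitrary, so the correlations between edges can have either sign. General references on percolation are \cite{Grimmett,LP}.

Let $\cC_o$ be the open cluster of the origin. For a percolation measure $\mu$, we set
\[
\theta(\mu):=\mu(|\cC_o|=\infty).
\]
A basic question about any family of such measures is whether $\theta$ is continuous, and in particular whether it vanishes at the critical point.

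For Bernoulli percolation this was proved on $\ZZ^2$ by Harris \cite{Harris} and Kesten \cite{Kesten}, in high dimensions by Hara and Slade \cite{HS} and Fitzner and van der Hofstad \cite{FH}, on nonamenable Cayley graphs by Benjamini, Lyons, Peres and Schramm \cite{BLPS}, and on transitive graphs of exponential growth by Hutchcroft \cite{Hut16}. The remaining cases were settled only recently. Kozma and Nitzan \cite{KN} reduced the problem on $\ZZ^d$ to a gluing inequality for product measures, which was established in 2026 \cite{Leder,OAI1}. The conjecture of Benjamini and Schramm \cite{BS} for bond percolation on quasi-transitive graphs was resolved in \cite{OAI2}, and independent long-range models were treated in \cite{Pei}. Wu and Yang \cite{WY} then found a short proof on $\ZZ^d$, $d\geq3$, based on a different inequality for product measures.

Much less is known when the edges are dependent. In the plane there are general criteria, see \cite{Baldasso}, but without positive association even planar questions are delicate \cite{KK}. Finite energy alone is not enough: answering a question from \cite{BHS}, H\"aggstr\"om and Mester \cite{HM} constructed an invariant finite-energy percolation whose infinite cluster is destroyed by every independent thinning. We know of no earlier result that excludes critical percolation for a general class of finite-range dependent models on $\ZZ^3$.

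It is tempting to condition on $\xi$ and to apply the inequalities for product measures. This destroys translation invariance. The conditional probability that a given ball is connected to infinity is a non-local function of $\xi$, and the places where it is small are only known to have low density. They could still form surfaces separating the other places from each other, and then the conditional inequalities say nothing about long distances. We therefore prove an inequality directly for the averaged measure.

Our main result is the following. We say that $G$ has \emph{at least cubic growth} if its balls satisfy $|B_r|\geq c r^3$ for some $c>0$ and all $r\geq1$. By Gromov's theorem and its refinements (see \cite[Chapter 7]{LP}), the only infinite groups excluded by this condition are those that are virtually $\ZZ$ or virtually $\ZZ^2$.

\begin{theorem}\label{thm:main}
Let $G$ be a Cayley graph of at least cubic growth, for instance $\ZZ^d$ with $d\geq 3$. For every $\rho\geq1$ and $\eps\in(0,1/2]$,
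\[
\lim_{n\to\infty}\ \sup_{\mu\in\cM(\rho,\eps)}\mu(n\leq|\cC_o|<\infty)=0.
\]
\end{theorem}

The event $\{|\cC_o|\geq n\}$ depends on finitely many edges. Theorem~\ref{thm:main} thus says that $\theta$ is a uniform limit of continuous functions, and we obtain the following.

\begin{corollary}\label{cor:main}
Under the same assumptions, $\theta$ is continuous on $\cM(\rho,\eps)$ for the topology of weak convergence. In particular, let $(\mu_t)_{t\in[0,1]}$ be a weakly continuous family in $\cM(\rho,\eps)$ with $\theta(\mu_0)=0<\theta(\mu_1)$, and let $t_c:=\inf\{t:\theta(\mu_t)>0\}$. Then $\theta(\mu_{t_c})=0$.
\end{corollary}

The proof has four steps, and follows the general plan of \cite{WY}. First, we show that two large clusters rarely come close to each other. This is Hutchcroft's two-ghost version \cite{Hut20} of the argument of Aizenman, Kesten and Newman \cite{AKN}. Second, we show that if a set is very likely to meet a large cluster, then it remains so after conditioning on the presence of two distinct large clusters. Third, we deduce a finite-size criterion, using the counting argument of \cite{WY} on amenable graphs and a mass transport in the manner of \cite{BLPS} on nonamenable ones. Finally, we conclude by compactness.

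The new part is the second step. For product measures it is the separation inequality of Wu and Yang, and we borrow their device of placing weights on pairs of clusters during an exploration. We observe that, with a smaller exponent, each step of the exploration leaves a surplus, proportional to the weight of the configurations in which the explored edge is pivotal. We reveal $\xi$ just ahead of the exploration, at a time when all the edges that it affects are still unexplored. A local modification, in the spirit of Aizenman and Grimmett \cite{AG}, then shows that the surplus pays for revealing $\xi$.

\section{Definitions}\label{sec:def}

Let $G$ be the Cayley graph of an infinite, finitely generated group $\Gamma$, which acts on $G$ by left multiplication. We write $o$ for the identity, $\Delta$ for the degree, $B_r(x)$ for the ball of radius $r$ around $x$ in the graph distance, and $B_r=B_r(o)$. Clusters are regarded as sets of vertices, and $\cC_x$ is the cluster of $x$. An edge \emph{touches} a set of vertices if it has at least one endpoint in it.

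\textbf{Definition of the models.} Fix an integer $\rho\geq1$ and $\eps\in(0,1/2]$. Let $\xi=(\xi_x)_{x\in\Gamma}$ be i.i.d.\ random variables with values in a standard Borel space. We call $\xi$ the \emph{environment}. Let $(p_e)$ be measurable functions of $\xi$, indexed by the edges, with the following properties:
\begin{enumerate}
\item[\textbf{E1}] \textbf{(Translation invariance)} $p_{\gamma e}(\gamma\xi)=p_e(\xi)$ for every $\gamma\in\Gamma$, where $(\gamma\xi)_x=\xi_{\gamma^{-1}x}$;
\item[\textbf{E2}] \textbf{(Finite range)} if $e=xy$, then $p_e$ depends only on the restriction of $\xi$ to $B_\rho(x)\cap B_\rho(y)$;
\item[\textbf{E3}] \textbf{(Ellipticity)} $\eps\leq p_e\leq1-\eps$.
\end{enumerate}
Given $\xi$, let the variables $\omega_e\in\{0,1\}$ be independent with means $p_e(\xi)$, and call $e$ open if $\omega_e=1$. We define $\cM(\rho,\eps)$ to be the set of all laws of $\omega$ that arise in this way. Both the law of $\xi_o$ and the functions $p_e$ are allowed to vary.

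\begin{example}
Constant functions $p_e$ give Bernoulli percolation. More generally, one can take $p_{xy}=f(\xi_x,\xi_y)$ for any symmetric measurable function $f$ with values in $[\eps,1-\eps]$. If $f$ favours edges whose endpoints have different types, we obtain a soft version of AB percolation, which is not monotone in the environment.
\end{example}

\begin{example}
Let $\omega'$ be any block factor, that is, any bond percolation obtained from an i.i.d.\ field by a translation-equivariant rule of finite range. For instance, $\omega'$ may be the state of a cellular automaton after finitely many steps from an i.i.d.\ initial state. Flipping each edge of $\omega'$ independently with probability $\eps$ gives a law in $\cM(\rho,\eps)$ for a suitable $\rho$. Corollary~\ref{cor:main} applies to any continuous change in the parameters of the rule, of the underlying field or of the noise, as long as the range stays bounded and the flipping probability stays away from $0$ and $1$.
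\end{example}

\begin{example}
Property \textbf{E3} cannot be removed. Let each $x\in\ZZ^d$ choose one of the $d$ edges joining it to a vertex with a larger sum of coordinates, uniformly and independently, and keep each chosen edge with probability $t$. This is a block factor, and for $t=1$ every cluster is infinite. For $t<1$, the path of kept choices starting from any vertex ends after finitely many steps, and each cluster consists of the vertices whose paths end at one given vertex. By the mass-transport principle, all clusters are then finite.
\end{example}

\textbf{Definition of the auxiliary variables.} We enlarge the probability space by two families of variables, independent of each other and of $(\xi,\omega)$, and we write $\PP$ for the joint law. Each vertex is \emph{marked} with probability $1/2$, independently. Each vertex also carries an independent uniform label in $[0,1]$. For an integer $n\geq2$, a vertex is \emph{$n$-green} if its label is at most $1/n$, and a cluster is $n$-green if it contains an $n$-green vertex. We omit $n$ when it is fixed. Almost surely, every infinite cluster is green.

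For finite sets of vertices $A,A',S$ and an integer $k\geq1$, we consider the events
\begin{align*}
D_n(A,A')&:=\{\text{there are distinct $n$-green clusters $X,Y$ with $X\cap A\neq\emptyset$, $Y\cap A'\neq\emptyset$}\},\\
T_n(k)&:=\{\text{$B_k$ meets two distinct $n$-green clusters, at least one of them finite}\},\\
V_n(S)&:=\{\text{no marked vertex of $S$ lies in an $n$-green cluster}\}.
\end{align*}
As $n\to\infty$, the events $V_n(S)$ increase, up to a null set, to the event $V_\infty(S)$ that no marked vertex of $S$ lies in an infinite cluster.

When $n$ is fixed, we use the word \emph{bit} for the state of an edge, the mark of a vertex or the colour of a vertex. The value $1$ stands for open, marked and green, respectively. We write $\sigma$ for the configuration of all bits. Given $\xi$, the bits are independent. If $F$ is a finite set of edges and marks, then every assignment of values on $F$ has conditional probability at least $\eps^{|F|}$. Hence, for every measurable $\Phi\geq0$,
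\begin{equation}\label{eq:energy}
\EE\Big[\sum_{\tilde\sigma}\Phi(\tilde\sigma)\Big]\leq\eps^{-|F|}\,\EE[\Phi(\sigma)],
\end{equation}
where the sum is over the configurations $\tilde\sigma$ that agree with $\sigma$ outside $F$.

\section{Proof of main result}

We will use two classical facts, both of which can be found in \cite[Chapters 7 and 8]{LP}. The first is the \emph{mass-transport principle}. If $f:\Gamma\times\Gamma\to\mathbb{R}$ satisfies $f(\gamma x,\gamma y)=f(x,y)$ for every $\gamma\in\Gamma$, and if $f\geq0$ or $\sum_y|f(o,y)|<\infty$, then
\[
\sum_{y\in\Gamma}f(o,y)=\sum_{x\in\Gamma}f(x,o).
\]
The second is the theorem of Burton and Keane \cite{BK}: an invariant insertion-tolerant percolation on an amenable Cayley graph has at most one infinite cluster almost surely. By \textbf{E3}, it applies to every law in $\cM(\rho,\eps)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
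All constants below may depend on $G$, $\rho$ and $\eps$, but not on the law $\mu\in\cM(\rho,\eps)$.

\medskip
\textbf{Step 1:} We show that for every $k\geq1$ there is a constant $C_k$ such that
\begin{equation}\label{eq:twoghost}
\PP(T_n(k))\leq C_k\,n^{-1/2}\qquad\text{for every }n\geq2.
\end{equation}

For an edge $e$, let $T_e$ be the event that its endpoints lie in distinct green clusters, at least one of which is finite. Let $U_e$ be the number of finite green clusters that $e$ touches. Changing $e$ from closed to open decreases $U_e$ by one if $T_e$ holds when $e$ is closed, and leaves $U_e$ unchanged otherwise. Since $e$ is closed on $T_e$, conditioning on $\xi$ and on all other bits gives
\[
\EE[(p_e-\omega_e)U_e]=\EE[p_e\one_{T_e}]\geq\eps\,\PP(T_e).
\]
For a finite cluster $K$, let $Z(K)$ be the sum of $p_e-\omega_e$ over the edges touching $K$. We apply the mass-transport principle to
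\[
f(x,y)=\EE\Big[\frac{\one\{\cC_y\text{ is finite and green}\}}{|\cC_y|}\sum_{e\ni x,\ e\text{ touches }\cC_y}(p_e-\omega_e)\Big],
\]
which satisfies $\sum_y|f(o,y)|\leq2\Delta$. Given $(\xi,\omega)$, a finite cluster $K$ is green with probability at most $\min\{1,|K|/n\}$. We obtain
\[
\eps\sum_{e\ni o}\PP(T_e)\leq\sum_y f(o,y)=\sum_x f(x,o)\leq2\,\EE\Big[\frac{|Z(\cC_o)|}{\max\{n,|\cC_o|\}};\ |\cC_o|<\infty\Big].
\]

Now condition on $\xi$, and explore $\cC_o$ by revealing the edges that touch it one at a time. The partial sums $Z_i$ of $p_e-\omega_e$, kept constant once the exploration ends, form a martingale whose increments have variance at most $1/4$. By Doob's inequality, $\EE[\max_{i\leq m}|Z_i|]\leq\sqrt m$. The exploration takes at most $\Delta|\cC_o|$ steps. Splitting according to the least $j\geq0$ with $|\cC_o|\leq2^jn$, we bound the last expectation by
\[
\sum_{j\geq0}\frac{\sqrt{\Delta2^jn}}{2^{j-1}n}\leq7\sqrt{\Delta/n}.
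\]
Thus $\PP(T_e)\leq14\eps^{-1}\sqrt{\Delta/n}$ for every edge $e$.

Suppose that $T_n(k)$ occurs, and let $K$ be a finite green cluster meeting $B_k$. Take a self-avoiding path in $B_k$ that starts in $K$ and stops at its first vertex in a different green cluster. Open all its edges except the last one, $e$. This only adds finitely many non-green, hence finite, clusters to $K$, so $T_e$ holds in the new configuration. Now \eqref{eq:twoghost} follows from \eqref{eq:energy}, applied to the edges inside $B_k$.

\medskip
\textbf{Step 2:} Set
\[
\lambda:=\frac\eps2,\qquad N:=(\Delta+1)|B_{2\rho}|,\qquad L:=\eps^{-N},\qquad\kappa:=\frac{\eps^2}{24L^6}.
\]
We show that for every $n\geq2$ and all finite sets $A,A',S$, the events $D=D_n(A,A')$ and $V=V_n(S)$ satisfy
\begin{equation}\label{eq:separation}
\PP(D\cap V)\leq\PP(V)^\kappa\,\PP(D).
\end{equation}

Let $\Lambda$ be a ball containing $A\cup A'\cup S$, and declare every vertex outside $\Lambda$ to be green. As $\Lambda$ increases to $\Gamma$, the indicators of the modified events converge almost surely to those of $D$ and $V$. It is therefore enough to prove \eqref{eq:separation} with this modification, which we keep until the end of this step.

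\emph{The exploration.} We explore the clusters of the marked vertices of $S$, keeping a set $R$ of vertices known to belong to these clusters. Initially $R=\emptyset$ and nothing is revealed. An unrevealed bit is \emph{available} if it is
\begin{enumerate}
\item[(a)] the colour of a vertex of $R$, or
\item[(b)] the mark of a vertex $u\in S\setminus R$, or
\item[(c)] the state of an edge joining $R$ to a vertex $u\notin R$.
\end{enumerate}
At each step we select the first available bit $e$ in some fixed order. In case (a) we simply reveal it. In cases (b) and (c) we call $u$ the \emph{target} of the step. We then first reveal the part of $\xi|_{B_\rho(u)}$ that is not yet known, next we reveal $e$, and we add $u$ to $R$ if $e$ has value $1$. We stop when $R$ is known to contain a green vertex, in which case $V$ fails, or otherwise when no bit is available, in which case $V$ holds. The number $\tau$ of steps is bounded, because $\Lambda$ is finite.

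Let $\cF_t$ be the information revealed in the first $t$ steps. Let $\cF'_t$ consist of $\cF_t$ and the environment revealed at step $t+1$. By \textbf{E2}, the probability of each revealed edge depends only on revealed variables $\xi_x$. Consequently, given $\cF_t$ or $\cF_t'$, the unrevealed variables $\xi_x$ are i.i.d.\ with their original law, and given also $\xi$, the unrevealed bits are independent with their original probabilities. Define
\[
v_t:=\PP(V\mid\cF_t).
\]
Then $v_0=\PP(V)$ and $v_\tau=\one_V$.

Consider step $t+1$ on the event $\{t<\tau\}$, and let $e$ be the selected bit. Given $\cF'_t$, it is independent of all other bits. We write $p$ for its conditional mean, and $\sigma^0,\sigma^1$ for the configurations obtained by setting it to $0$ and $1$. We say that $e$ is \emph{pivotal} if $\sigma^0\in V$ and $\sigma^1\notin V$. Let
\[
v':=\PP(V\mid\cF'_t),\qquad\alpha_i:=\frac{\PP(\sigma^i\in V\mid\cF'_t)}{v'}\quad(i=0,1).
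\]
Here $v'>0$, since $V$ holds if all available bits are $0$. The event $V$ is decreasing in the bits and $p\leq1-\eps$, so
\begin{equation}\label{eq:alpha}
(1-p)\alpha_0+p\alpha_1=1,\qquad0\leq\alpha_1\leq1\leq\alpha_0\leq1/\eps.
\end{equation}

\emph{The weights.} To every set of vertices $X$ we assign $\cF_t$-measurable weights $W_t(X)>0$, by setting $W_0(X)=1$ and
\[
\frac{W_{t+1}(X)}{W_t(X)}=
\begin{cases}
1&\text{if $e$ is an edge that touches $X$ and has value $0$},\\
1+\lambda(\alpha_i-1)&\text{otherwise, where $i$ is the value of $e$}.
\end{cases}
\]
Note that $W_t(X)$ depends on $X$ only through the set of revealed closed edges that touch $X$. Let $\cP(\sigma)$ be the finite set of pairs $(X,Y)$ of distinct green clusters with $X\cap A\neq\emptyset$ and $Y\cap A'\neq\emptyset$. With the convention that an empty maximum is $0$, define
\[
M_t(\sigma):=\max_{(X,Y)\in\cP(\sigma)}\max\{W_t(X),W_t(Y)\},\qquad
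J_t(\sigma):=\one_V(\sigma)\max_{(X,Y)\in\cP(\sigma)}\sqrt{W_t(X)W_t(Y)}.
\]
When we evaluate $M_t$ or $J_t$ at a modified configuration, only bits unrevealed at time $t$ are changed, so the function $W_t$ stays the same. All quantities are kept constant after time $\tau$, and $v_t^{-\kappa}J_t$ is interpreted as $0$ when $v_t=0$. We will prove that
\begin{equation}\label{eq:monotone}
\EE[M_{t+1}]\leq\EE[M_t]\qquad\text{and}\qquad\EE[v_{t+1}^{-\kappa}J_{t+1}]\geq\EE[v_t^{-\kappa}J_t].
\end{equation}
This gives \eqref{eq:separation}, because then
\[
\PP(V)^{-\kappa}\,\PP(D\cap V)=\EE[v_0^{-\kappa}J_0]\leq\EE[J_\tau]\leq\EE[M_\tau]\leq\EE[M_0]=\PP(D).
\]

\emph{The first inequality in \eqref{eq:monotone}.} Condition on $\cF'_t$ and on all bits other than $e$, and write $m_i=M_t(\sigma^i)$. If $e$ has value $1$, then $M_{t+1}=(1+\lambda(\alpha_1-1))m_1$. Suppose that $e$ has value $0$, and let $X$ belong to a pair in $\cP(\sigma^0)$. If $e$ is an edge touching $X$, then $W_{t+1}(X)\leq m_0$. Otherwise $X$ is also a green cluster of $\sigma^1$. Its partner may grow when $e$ is set to $1$, but it stays green and distinct from $X$, so $W_t(X)\leq\min\{m_0,m_1\}$. In both cases $W_{t+1}(X)\leq m_0+\lambda(\alpha_0-1)m_1$. By \eqref{eq:alpha}, the conditional mean of $M_{t+1}$ is thus at most
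\[
(1-p)\big(m_0+\lambda(\alpha_0-1)m_1\big)+p\big(1+\lambda(\alpha_1-1)\big)m_1=(1-p)m_0+pm_1,
\]
which is the conditional mean of $M_t$.

\emph{The surplus from revealing the bit.} We turn to the second inequality in \eqref{eq:monotone}. Define
\[
J':=\EE[J_t\mid\cF'_t],\qquad I':=\PP(e\text{ is pivotal}\mid\cF'_t),\qquad\Pi':=\EE[J_t(\sigma^0)\one\{e\text{ is pivotal}\}\mid\cF'_t].
\]
We claim that
\begin{equation}\label{eq:surplus}
\EE[v_{t+1}^{-\kappa}J_{t+1}\mid\cF'_t]\geq(v')^{-\kappa}\Big(J'+\frac\lambda6\,p(1-p)\frac{I'\,\Pi'}{v'}\Big).
\end{equation}
Condition again on $\cF'_t$ and on all bits other than $e$, and note that $v_{t+1}=\alpha_iv'$ when $e$ has value $i$. Configurations with $\sigma^0\notin V$ contribute nothing, and two cases remain.

Suppose first that $\sigma^1\in V$. Then $e$ is not of type (a), and almost surely $\alpha_1>0$. If $e$ is an edge, its cluster in $\sigma^1$ contains a marked vertex of $S$ and is therefore not green. Hence, whether $e$ is an edge or a mark, $\sigma^0$ and $\sigma^1$ have the same green clusters, and $e$ is not an edge touching one of them. It follows that $J_t(\sigma^0)=J_t(\sigma^1)$, and that $(v_{t+1}/v')^{-\kappa}J_{t+1}=\varphi(\alpha_i)J_t$ when $e$ has value $i$, where $\varphi(s):=s^{-\kappa}(1-\lambda+\lambda s)$. For $0<s\leq1/\eps$ we have $\lambda s\leq1/2\leq1-\lambda$, and so
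\[
\varphi''(s)=\kappa s^{-\kappa-2}\big((1-\lambda)(1+\kappa)-\lambda(1-\kappa)s\big)\geq0.
\]
By \eqref{eq:alpha} and convexity, $(1-p)\varphi(\alpha_0)+p\varphi(\alpha_1)\geq1$. Thus the conditional mean of $(v_{t+1}/v')^{-\kappa}J_{t+1}$ is at least that of $J_t$.

Suppose next that $e$ is pivotal. If $e$ has value $1$, then $J_t=J_{t+1}=0$. If $e$ is an edge with value $0$, its endpoint in $R$ lies in a cluster that is not green, so $e$ touches at most one cluster in each pair of $\cP(\sigma^0)$. Writing $a=\alpha_0-1$, we conclude that for a bit of any type with value $0$,
\[
(v_{t+1}/v')^{-\kappa}J_{t+1}\geq(1+a)^{-\kappa}\sqrt{1+\lambda a}\;J_t\geq(1-\kappa a)\Big(1+\frac{\lambda a}3\Big)J_t\geq\Big(1+\frac{\lambda a}6\Big)J_t.
\]
Here we used $\lambda a\leq1/2$ and $\kappa\leq\lambda/12$. The value $0$ has probability $1-p$, and $a=pI'/v'$. Averaging over the other bits proves \eqref{eq:surplus}.

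\emph{The cost of revealing the environment.} If no new variable $\xi_x$ is revealed at step $t+1$, then $v'=v_t$ and \eqref{eq:surplus} gives $\EE[v_{t+1}^{-\kappa}J_{t+1}\mid\cF_t]\geq v_t^{-\kappa}\EE[J_t\mid\cF_t]$. We now prove the same inequality when some new variable is revealed. In this case $e$ is of type (b) or (c), so $p(1-p)\geq\eps/2$. Let $u$ be the target, and let $Q$ be the union of the balls $B_\rho(x)$ over the vertices $x$ at which $\xi_x$ is newly revealed. Each of these balls contains $u$, so $Q$ is connected and $u\in Q\subset B_{2\rho}(u)$.

The set $Q$ contains no earlier target, since $\xi$ has already been revealed within distance $\rho$ of every earlier target. Every vertex of $R$, every endpoint of a revealed edge and every vertex with a revealed mark is an earlier target. Therefore $Q\cap R=\emptyset$, and the set
\[
F:=\{\text{edges touching }Q\}\cup\{\text{marks of vertices of }Q\}
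\]
consists of at most $N$ bits, all of them unrevealed. Let $F_0\subset F$ be the set of edges with both endpoints in $Q$. By \textbf{E2}, the newly revealed variables affect only the probabilities of edges in $F_0$.

Let $v,J,I,\Pi$ be the conditional expectations of $v',J',I',\Pi'$ given $\cF_t$, so that $v=v_t$. By \textbf{E3}, changing the newly revealed variables changes the probability of any assignment on $F_0$, given the rest of $\xi$, by a factor of at most $L$. Hence
\begin{equation}\label{eq:ratio}
v'\leq Lv,\qquad I'\geq I/L,\qquad\Pi'\geq\Pi/L.
\end{equation}
The key estimates are
\begin{equation}\label{eq:key}
|v'-v|\leq LI\qquad\text{and}\qquad|J'-J|\leq L\Pi.
\end{equation}

To prove them, let $\Psi$ be either $\one_V$ or $J_t$. Given $\cF_t$, the function $\Psi$ depends only on the marks and on the collection of green clusters. Let $\osc\Psi(\sigma)$ be the difference between the largest and the smallest value of $\Psi$ on the configurations that agree with $\sigma$ outside $F_0$. These two values are functions of the bits outside $F_0$, whose conditional law does not depend on the newly revealed variables. Therefore
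\begin{equation}\label{eq:osc}
\big|\EE[\Psi\mid\cF'_t]-\EE[\Psi\mid\cF_t]\big|\leq\EE[\osc\Psi\mid\cF_t].
\end{equation}

Suppose that $\osc\Psi(\sigma)>0$, and let $\sigma^*$ be a configuration attaining the largest value. Then $\Psi(\sigma^*)\geq\osc\Psi(\sigma)>0$, so $\sigma^*\in V$. Some green cluster of $\sigma^*$ meets $Q$, as otherwise no change on $F_0$ could alter the green clusters. Choose a self-avoiding path $u=z_0,z_1,\dots,z_m$ in $Q$, possibly with $m=0$, such that $z_m$ lies in a green cluster $K$ of $\sigma^*$ and $z_0,\dots,z_{m-1}$ lie in clusters that are not green. Define $\tilde\sigma$ from $\sigma^*$ by unmarking $z_0,\dots,z_{m-1}$, closing every edge that touches one of these vertices, and then opening the edges of the path. This configuration agrees with $\sigma$ outside $F$, and it has the following properties.
\begin{itemize}
\item Its green clusters are those of $\sigma^*$, except that $K$ is replaced by $\tilde K=K\cup\{z_0,\dots,z_{m-1}\}$. The added vertices are unmarked, so $\tilde\sigma\in V$.
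\item No revealed edge touches $Q$, so $W_t(\tilde K)=W_t(K)$. Every pair in $\cP(\sigma^*)$ thus gives a pair in $\cP(\tilde\sigma)$ with the same weights. Hence $\Psi(\tilde\sigma)\geq\Psi(\sigma^*)$.
\item The target $u$ lies in $\tilde K$. Setting $e$ to $1$ either marks $u\in S$, or joins $u$ to $R$ and hence to a marked vertex of $S$. In both cases $V$ fails. Thus, in $\tilde\sigma$, the bit $e$ has value $0$ and is pivotal.
\end{itemize}
We have shown that $\osc\Psi(\sigma)$ is at most the sum of $\Phi:=\Psi\cdot\one\{e\text{ has value $0$ and is pivotal}\}$ over the configurations that agree with $\sigma$ outside $F$. The bits in $F$ are unrevealed, so \eqref{eq:energy} holds conditionally on $\cF_t$, and gives $\EE[\osc\Psi\mid\cF_t]\leq L\,\EE[\Phi\mid\cF_t]$. The last expectation is at most $I$ if $\Psi=\one_V$, and at most $\Pi$ if $\Psi=J_t$. Together with \eqref{eq:osc}, this proves \eqref{eq:key}.

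We can now compare the cost with the surplus. Since $s^{-\kappa}\geq1-\kappa(s-1)$ for $s>0$, and $v'-v$ has conditional mean $0$, \eqref{eq:key} gives
\[
\EE\big[(v'/v)^{-\kappa}J'\mid\cF_t\big]\geq J-\frac\kappa v\,\EE\big[(v'-v)(J'-J)\mid\cF_t\big]\geq J-\kappa L^2\,\frac{I\,\Pi}v.
\]
By \eqref{eq:ratio} and $\kappa\leq1$, we also have
\[
(v'/v)^{-\kappa}\,\frac\lambda6\,p(1-p)\frac{I'\,\Pi'}{v'}\geq\frac{\eps^2}{24L^4}\,\frac{I\,\Pi}v=\kappa L^2\,\frac{I\,\Pi}v.
\]
Inserting these two bounds in \eqref{eq:surplus}, we get $\EE[v_{t+1}^{-\kappa}J_{t+1}\mid\cF_t]\geq v^{-\kappa}J$. This completes the proof of \eqref{eq:monotone}, and hence of \eqref{eq:separation}.

\medskip
\textbf{Step 3:} We prove the following finite-size criterion. For every $\eta>0$ there exists $\delta>0$ such that, for every $k\geq1$, there exists $n\geq2$ for which every law in $\cM(\rho,\eps)$ satisfies
\begin{equation}\label{eq:criterion}
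\PP(V_n(B_k))\leq\delta\quad\Longrightarrow\quad\PP(\cC_o\text{ is finite and $n$-green})\leq\eta.
\end{equation}

Assume first that $G$ is nonamenable. Then there is $\iota>0$ such that every finite set $X$ has at least $\iota|X|$ neighbours outside $X$. In particular, at least $\iota|K|$ vertices lie at distance exactly $k+1$ from any finite cluster $K$. Let each vertex of a finite green cluster $K$ send mass $1/|K|$ to each of these vertices. The mass received by $o$ is the number of finite green clusters at distance exactly $k+1$ from $o$, which is at most $|B_{k+1}|$. If this number is positive and $T_n(k+1)$ fails, then it equals $1$ and no green cluster meets $B_k$, so that $V_n(B_k)$ holds. The mass-transport principle and \eqref{eq:twoghost} give
\[
\iota\,\PP(\cC_o\text{ is finite and $n$-green})\leq\PP(V_n(B_k))+|B_{k+1}|\,C_{k+1}\,n^{-1/2}.
\]
Hence \eqref{eq:criterion} holds with $\delta=\iota\eta/2$ and $n$ large.

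Assume now that $G$ is amenable. In this case we follow \cite[Section 2]{WY}. Define $\delta$ by $(2\delta)^\kappa=1/5$, fix $k$, and let $q_j:=\PP(V_{7^j}(B_k))$ for $j\geq1$. This sequence increases to $q_\infty:=\PP(V_\infty(B_k))$. We bound $q_{j+1}-q_j$ under the assumption that $q_j\leq2\delta$.

Put $n=7^j$, and define
\[
h(x,y):=\PP\big(D_n(B_k(x),B_k(y))\big),\qquad H(r):=\sup\{h(x,y):y\in B_r(x)\}.
\]
Let $x,y,z$ be any vertices. If $D_n(B_k(x),B_k(y))$ holds and $V_n(B_k(z))$ fails, then $B_k(z)$ meets a green cluster, which differs from at least one of the two clusters witnessing the first event. By \eqref{eq:separation},
\[
h(x,y)\leq\tfrac15\,h(x,y)+h(x,z)+h(z,y).
\]
Choosing $z$ in the middle of a geodesic from $x$ to $y$, we find $H(2r)\leq\frac52H(r)$ for every integer $r\geq1$. There is at most one infinite cluster, so $H(1)\leq\PP(T_n(k+1))$. By \eqref{eq:twoghost},
\begin{equation}\label{eq:H}
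H(2^{j+1})\leq C_{k+1}(5/2)^{j+1}\,7^{-j/2}.
\end{equation}

Let $E_x:=V_{7n}(B_k(x))\setminus V_n(B_k(x))$, an event of probability $q_{j+1}-q_j$. On $E_x$, the ball $B_k(x)$ meets a cluster that is $n$-green but not $7n$-green. Thus, on $E_x\cap E_y$, either $D_n(B_k(x),B_k(y))$ holds, or a single cluster that is not $7n$-green meets both balls. For fixed $x$, the expected number of $y\in\Gamma$ for which the second alternative holds is at most
\[
|B_k|\sum_{w\in B_k(x)}\EE\big[|\cC_w|\,\one\{\cC_w\text{ is not $7n$-green}\}\big]\leq|B_k|^2\sup_{m\geq1}m\Big(1-\frac1{7n}\Big)^m\leq7n|B_k|^2.
\]
We compare the first and second moments of the number of $x\in B_{2^j}$ for which $E_x$ holds. Using \eqref{eq:H} and $|B_{2^j}|\geq c\,8^j$, we obtain
\[
(q_{j+1}-q_j)^2\leq\frac{7|B_k|^2}c\Big(\frac78\Big)^j+\frac{5C_{k+1}}2\Big(\frac5{2\sqrt7}\Big)^j=:b_j^2.
\]
The sequence $(b_j)$ is summable, since $5<2\sqrt7$, and it does not depend on the law.

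Choose $j_0$ such that $\sum_{j\geq j_0}b_j\leq\min\{\delta,\eta/4\}$ and $C_k7^{-j_0/2}\leq\eta/4$, and now let $n=7^{j_0}$. If $q_{j_0}\leq\delta$, then by induction $q_j\leq2\delta$ and $q_{j+1}-q_j\leq b_j$ for every $j\geq j_0$. In particular, $q_\infty-q_{j_0}\leq\eta/4$. Suppose that $o$ is marked and that $\cC_o$ is finite and $n$-green. Then $V_n(B_k)$ fails. Moreover, either $V_\infty(B_k)$ holds, or $B_k$ meets an infinite cluster and $T_n(k)$ holds. The mark of $o$ is independent of $\omega$ and of the labels, so
\[
\tfrac12\,\PP(\cC_o\text{ is finite and $n$-green})\leq q_\infty-q_{j_0}+\PP(T_n(k))\leq\eta/2.
\]
This proves \eqref{eq:criterion}.

\medskip
\textbf{Step 4:} Suppose that the theorem is false. Then there are $\eta>0$, laws $\mu_i\in\cM(\rho,\eps)$ and integers $n_i\to\infty$ such that
\begin{equation}\label{eq:false}
\mu_i(n_i\leq|\cC_o|<\infty)\geq2\eta\qquad\text{for every }i.
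\end{equation}
Passing to a subsequence, we may assume that $\mu_i$ converges weakly to a percolation measure $\mu$. We do not need $\mu$ to belong to $\cM(\rho,\eps)$. It is invariant, and under $\mu$ any two sets of edges at distance more than $2\rho$ are independent, so $\mu$ is ergodic. For every fixed $m$ we have $\mu(|\cC_o|\geq m)=\lim_i\mu_i(|\cC_o|\geq m)\geq2\eta$. Hence $\theta(\mu)>0$, and $\mu$-almost surely there is an infinite cluster.

Write $\PP_i$ and $\PP_\mu$ for the measures $\mu_i$ and $\mu$ together with the marks and labels, and let $\delta$ be given by Step 3. An infinite cluster almost surely contains a marked vertex, so we can fix $k$ with $\PP_\mu(V_\infty(B_k))<\delta$. Let $n$ be given by Step 3 for this $k$. Given $\omega$ and the marks, the probability of $V_n(B_k)$ is $(1-1/n)^{m}$, where $m\leq\infty$ is the size of the union of the clusters of the marked vertices of $B_k$. This is a continuous function of $\omega$, so
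\[
\lim_{i\to\infty}\PP_i(V_n(B_k))=\PP_\mu(V_n(B_k))\leq\PP_\mu(V_\infty(B_k))<\delta.
\]
For large $i$ we can therefore apply \eqref{eq:criterion} to $\mu_i$, and we also have $n_i\geq n$. A cluster with at least $n$ vertices is $n$-green with probability greater than $1/2$. By \eqref{eq:false},
\[
\eta<\PP_i(\cC_o\text{ is finite and $n$-green})\leq\eta,
\]
which is a contradiction.
\end{proof}

\begin{remark}
Keeping each open edge of a model in $\cM(\rho,\eps)$ independently with probability $t\in[1/2,1]$ gives a model in $\cM(\rho,\eps/2)$. By Corollary~\ref{cor:main}, a model in $\cM(\rho,\eps)$ that percolates still does so after a sufficiently weak thinning. Thus, in dimensions $d\geq3$, the behaviour asked about in \cite{BHS} and exhibited in \cite{HM} cannot occur in this class.
\end{remark}

\begin{remark}
The inequality \eqref{eq:separation} holds on every Cayley graph. The growth assumption enters only in Step 3, where it ensures that $(b_j)$ is summable, and our argument does not cover $\ZZ^2$. It also does not cover site percolation, since a closed site can be adjacent to $R$ and to both clusters of a pair, or finitely dependent environments that are not block factors.
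\end{remark}

\end{document}
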